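\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\Db}{\overline D}
\newcommand{\eps}{\varepsilon}
\title{Blow up for all large amplitudes of co-rotational wave maps\\ from $S^2\times\RR$ and $\RR^2\times\RR$ to $S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that large co-rotational wave maps into $S^2$ blow up in the energy critical dimension. Let $(u_0,u_1)$ be any nonzero smooth data for the polar angle, given on $S^2$, on another closed surface of revolution, or with compact support on $\RR^2$. Then for all sufficiently large $A$ the solution with data $A(u_0,u_1)$ becomes singular in finite time, in both time directions. No closeness to a harmonic map is assumed, and there is no condition on signs or degree. In the plane this is the large data blow up conjectured by Bizo\'n, Chmaj and Tabor. It follows from an explicit criterion. As long as the wave map is smooth, the free scalar wave with the same data has time averages at the pole which are bounded by a power of the \emph{logarithm} of the size of the data.
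\end{abstract}

\section{Introduction}
\subsection{Set-up and History}
Let $\Sigma$ be a smooth surface of revolution with metric $dr^2+h(r)^2d\theta^2$, where $r\in[0,\ell)$ is the distance from a pole. Thus $h$ is smooth and odd, $h'(0)=1$, and $h>0$ on $(0,\ell)$. The main examples are the plane, $h=r$, and the round sphere, $h=\sin r$. A closed surface has a second pole at $r=\ell$. The map $(t,r,\theta)\mapsto(e^{i\theta}\sin u,\cos u)\in S^2$ is a wave map if and only if $u=u(t,r)$ solves
\begin{equation}\label{wm}
u_{tt}=u_{rr}+\frac{h'}{h}u_r-\frac{\sin 2u}{2h^2}.
\end{equation}
Such maps are called co-rotational. The conserved energy is
\[
E=\int\Big(u_t^2+u_r^2+\frac{\sin^2u}{h^2}\Big)h\,dr .
\]
Data and solutions are called smooth if they extend to smooth odd functions of $r$. In particular $u(t,0)=0$. At a second pole the same is required of $u-u(t,\ell)$, with $u(t,\ell)\in\pi\ZZ$. Smooth data have a unique smooth solution for a short time. We say that it blows up if its lifespan is finite.

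Small energy solutions in the plane are global \cite{ST1,ST2}. Struwe \cite{S} showed that a singularity can only form through concentration of the harmonic map $Q(r)=2\arctan r$. This has since been refined to a complete decomposition into bubbles \cite{Co,JiK,DKMM,JL}.

Singular solutions were first constructed by Krieger, Schlag and Tataru \cite{KST} and, in higher equivariance classes, by Rodnianski and Sterbenz \cite{RS}. Shahshahani \cite{Sh} carried the construction of \cite{KST} over to the domain $S^2$, and his paper is our starting point. Rapha\"el and Rodnianski \cite{RR} found a stable regime for smooth data, whose rate was sharpened by Kim \cite{Ki}. Other co-rotational regimes are constructed in \cite{GK,JLR,Je,Ro}, and towers of bubbles in the second equivariance class in \cite{JKr,KP}. Colbrook \cite{Col} has recently obtained blow up for a large class of targets without symmetry.

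Each of these works produces special solutions, which near the singular point are perturbations of an explicit concentrating profile. They do not decide whether given large data blow up. The numerical experiments which preceded them addressed exactly this question. Bizo\'n, Chmaj and Tabor \cite{BCT} evolved families of co-rotational data depending on an amplitude, and conjectured that the solution blows up once the data are large enough. See also \cite{IL}. For the harmonic map heat flow a large data result was proved by Chang, Ding and Ye \cite{CDY}, using the comparison principle. Equation \eqref{wm} has no such principle, and since its energy is positive, the usual convexity arguments for focusing wave equations do not apply either. To our knowledge, no proof of large amplitude blow up for \eqref{wm} has appeared, on any surface.

\subsection{General Outline}
Our main result is the following.

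\begin{theorem}\label{main}
Let $\Sigma$ be a closed surface of revolution or the plane. Let $(u_0,u_1)\ne(0,0)$ be smooth data, compactly supported if $\Sigma=\RR^2$. There is $A_0$ such that for every $A\ge A_0$ the solution of \eqref{wm} with data $(Au_0,Au_1)$ blows up in finite time, both forward and backward. If $\Sigma$ is closed, this happens at a time $|t|<\ell$.
\end{theorem}

On a closed surface it is understood that $Au_0(\ell)\in\pi\ZZ$, which is no restriction when $u_0(\ell)=0$.

The mechanism is as follows. Since the nonlinearity is bounded, away from the poles a large solution should resemble the solution $\psi$ of the free scalar equation
\begin{equation}\label{free}
\psi_{tt}=\psi_{rr}+\frac{h'}{h}\psi_r
\end{equation}
with the same data. But $\psi$ need not vanish at the pole, whereas $u$ must. To make up the difference, $u$ has to wind many times around the target in a small disc. We show that a smooth solution cannot sustain this.

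To state the result quantitatively, let $0<T<\ell$, and let $B\ge2$ be such that
\begin{equation}\label{B}
\sum_{j=0}^2r^j\big(|\partial_r^{j+1}u_0|+|\partial_r^ju_1|\big)\le B\qquad\text{on }[0,T].
\end{equation}
Let $\psi$ be the finite energy solution of \eqref{free} with data $(u_0,u_1)$. Its mollifications in time are smooth, so $\psi(\cdot,0)$ is well defined as a distribution.

\begin{theorem}\label{criterion}
Let $\varphi\in C_c^\infty(0,T)$. There is $C=C(h,T,\varphi)$ with the following property. If \eqref{wm} has a smooth solution on the cone $\mathcal C=\{t\ge0,\ t+r\le T\}$ whose data satisfy \eqref{B}, then
\begin{equation}\label{crit}
\Big|\int\varphi(t)\psi(t,0)\,dt\Big|\le C(\log B)^6 .
\end{equation}
\end{theorem}

We make four remarks.

(1) The left side of \eqref{crit} is a linear functional of the data. In the plane it is computed from Poisson's formula
\begin{equation}\label{poisson}
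\psi(t,0)=\partial_t\int_0^t\frac{u_0\,r\,dr}{\sqrt{t^2-r^2}}+\int_0^t\frac{u_1\,r\,dr}{\sqrt{t^2-r^2}} .
\end{equation}
For example, data $(0,u_1)$ with $u_1\ge0$ blow up by time $1$ if $\int_0^{1/2}u_1r\,dr>C(\log B)^6$.

(2) The blow up is very stable within the co-rotational class. For a small $c>0$ depending on the profile, the data in Theorem \ref{main} may be changed by any smooth perturbation of size $cA$ in $L^2\times L^2$ and of size $\exp(cA^{1/6})$ in $C^3\times C^2$. This follows from \eqref{crit} and \eqref{green} below.

(3) Suppose that the data vanish near the poles and that $u_0=0$ or $u_1=0$. Then, as $A\to\infty$, the lifespan converges to the distance from the support of the data to the set of poles. This is proved at the end of Section 6.

(4) In the plane, smoothness at the origin is inessential. Cutting off the data near $r=0$ changes $B$ by a bounded factor and is a small perturbation in the energy norm. By the Cauchy theory of \cite{ST2}, Theorem \ref{criterion} therefore extends to finite energy solutions whose data are smooth for $r>0$ and satisfy \eqref{B} and $u_0(0)=0$.

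We do not determine the blow up rate, and we make no claim about other equivariance classes or about perturbations which break the symmetry.

\subsection{Overview of the Proof}
We write
\[
D=\partial_t+\partial_r,\qquad \Db=\partial_t-\partial_r,\qquad ds=\frac{dr}{h},\quad s=\log r+O(r^2).
\]
Outgoing and incoming rays are the integral curves of $D$ and $\Db$. Unlabelled norms are those of $L^2(h\,dr)$.

In Section 2 we observe that the derivatives $D^ju$, which describe radiation moving toward the pole, obey scale invariant bounds however concentrated the solution is. This is the only use we make of the higher norms of the data. Integration along characteristics in this problem goes back to \cite{CT,ST1}.

In Section 3 we show that the kinetic energy in a small disc is small on time average. The radius of the disc is $\exp(-C\log^3B)$, and this explicit dependence on the data is essential. The tool is a monotonicity formula in $r$ for the equation satisfied by $u_t$.

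At a time when the kinetic energy is small, $u$ is close to a chain of bubbles near the pole. If $|u|$ reaches $3\pi/2$, the chain has at least two members. In Sections 4 and 5 we show that the innermost two cannot coexist. For the heat flow, results in this spirit are due to van der Hout \cite{vdH} and T.~Kim \cite{TK}. The second bubble exerts a force on the first which does not weaken as the first shrinks. This feature of the co-rotational class also drives the solutions in \cite{Ro,JLR}. The difficulty is that the inner scale might oscillate arbitrarily fast, so we follow the force down to the time scale on which the inner bubble actually moves. We use the Bogomol'nyi variable and the repulsivity of its equation, as in \cite{RS,RR}, and the doubling argument of \cite{PQS}.

In Section 6 we select quiet times, in the manner of \cite{S,Co,JiK}, and deduce that $u$ is bounded on average near the pole. Comparison with \eqref{free} then gives both theorems. The appendix contains some facts about the free equation.

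\section{The Incoming Radiation}
In Sections 2, 3 and 6, $u$ is a solution as in Theorem \ref{criterion}, and constants do not depend on $u$ or $B$. The energy on each time slice of $\mathcal C$ is $O(B^2)$. Since
\begin{equation}\label{sup}
|u(t,R)|\lesssim1+\int_0^R|\sin u||u_r|\,dr,
\end{equation}
we have $|u|\lesssim B^2$ in $\mathcal C$.

\begin{lemma}\label{incoming}
For $(t,r)\in\mathcal C$ with $r>0$, let
\[
m(t,r)=1+Br^{1/8}+\sup_{r\le r'\le r+t}(r/r')^{1/8}\,|u(t+r-r',r')|.
\]
Then $r^j|D^ju(t,r)|\lesssim m(t,r)^j$ for $j=1,2,3$.
\end{lemma}

\begin{proof}
The function $U=\sqrt h\,u$ satisfies $\Db DU=r^{-3/2}(a_1u+a_2\sin2u)$, where $a_1,a_2$ are smooth functions of $r\in[0,T]$. Follow the incoming ray through $(t,r)$ back to time $0$. At its point of radius $r'$, the function $m$ is at most $(r'/r)^{1/8}m(t,r)$. If the lemma holds for orders less than $j$, then at this point
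\[
|\Db D^jU|\lesssim (r')^{-1/2-j}(r'/r)^{j/8}m(t,r)^j .
\]
At time $0$, \eqref{B} and \eqref{wm} give $|D^jU|\lesssim B(r')^{3/2-j}\lesssim Br^{1-j}$. Integration yields $r^{j-1/2}|D^jU|\lesssim m^j$, which proves the bound of order $j$.
\end{proof}

\section{The Kinetic Energy Near the Pole}
Set
\[
p=hu_t,\qquad z=hDp,\qquad S=\sin^2u .
\]
The kinetic energy is $\int p^2ds$.

\begin{proposition}\label{decay}
Let $T'<T$. There are $C,c>0$ such that for $0<\rho\le\exp(-C\log^3B)$,
\[
\int_{B^{-2}/2}^{T'}\int_{r<\rho}(p^2+z^2)\,ds\,dt\le\exp\big(-c|\log\rho|^{1/3}\big).
\]
\end{proposition}

\begin{proof}
Since $2Du_t=D^2u+\Db Du$, Lemma \ref{incoming} and \eqref{wm} give $|z|\lesssim|p|+|u_s|+B^4$. Hence on every time slice, and for every unit interval of $s$ in that slice,
\begin{equation}\label{crude}
\int_x^{x+1}(p^2+z^2)\,ds\le B^C .
\end{equation}

\emph{Step 1: a monotonicity formula.} Differentiating \eqref{wm} in time gives
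\[
p_{tt}-p_{rr}+\frac{h'}hp_r=\frac{2S+O(r^2)}{h^2}\,p .
\]
Equivalently,
\begin{equation}\label{pz}
Dp=\frac zh,\qquad h'p_t=\Db z+\frac2h(h'z-Sp)+O(r)p .
\end{equation}
For $q=z-h'p/2$ it follows that $h\Db q=-\frac32z+2Sp+O(r^2)(|p|+|z|)$. Computing $hD(\frac34p^2)-h\Db(q^2)$, we obtain
\begin{equation}\label{mono}
\partial_s\big(\tfrac34p^2+q^2\big)+h\,\partial_t\big(\tfrac34p^2-q^2\big)=3z^2-4Spz+2Sp^2+O(r^2)(p^2+z^2).
\end{equation}
As $0\le S\le1$, we have $3z^2-4Spz+2Sp^2\ge\frac25(z^2+Sp^2)$.

Choose a cutoff $0\le\chi(t)\le1$ which equals $1$ on $[B^{-2}/2,T']$, is supported in $[B^{-2}/4,(T+T')/2]$, and has $|\chi'|\lesssim B^2$. For $x\le-C\log B$ put
\[
\Gamma(x)=\int\chi\int_{-\infty}^x(z^2+Sp^2)\,ds\,dt,\qquad P(x)=\int\chi\int_x^{x+1}p^2\,ds\,dt .
\]
Multiply \eqref{mono} by $\chi$, integrate over $s<x'$, and average over $x'\in[x,x+1]$. Using \eqref{crude} for the errors, we get $\Gamma(x)\le B^C$ and
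\begin{equation}\label{GP}
\Gamma(x)\lesssim P(x)+\Gamma(x+1)-\Gamma(x)+B^Ce^x .
\end{equation}

\emph{Step 2: $\Gamma$ controls $P$.} We claim that for integers $k\ge1$,
\begin{equation}\label{PG}
P(x)\lesssim e^{-2k}+k\big(\Gamma(x+1)-\Gamma(x-k)\big)+k^2B^Ce^x .
\end{equation}
Use the coordinates $(\eta,s)$, where $\eta=t-r$. In these coordinates $\partial_\eta=\partial_t$, and the first equation in \eqref{pz} reads $\partial_sp=z$. Let $J$ be an interval of $\eta$ of length $e^x$, within distance $O(e^x)$ of the support of $\chi$, and set
\[
\gamma^2=\frac1{|J|}\int_J\int_{x-k}^{x+1}(z^2+Sp^2+r^4p^2)\,ds\,d\eta .
\]
Rescale $J$ to unit length. By \eqref{pz}, both derivatives of $p$ are $O(\gamma)$ in $H^{-1}$ of the square $J\times[x,x+1]$. Ne\v cas' inequality \cite{Ne} states that $\|p-\bar p\|_{L^2}\lesssim\|\nabla p\|_{H^{-1}}$ on a square, where $\bar p$ is the mean. Combining it with $\partial_sp=z$, we find
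\[
\|p(\cdot,s)-\bar p\|_{L^2(J)}\lesssim\sqrt k\,\gamma\qquad\text{for all }s\in[x-k,x+1].
\]
Choose $s\in[x-k,x-k+1]$ at which the mean of $Sp^2$ over $J$ is at most $\gamma^2$. The identity
\[
p=\tfrac12h\,\partial_t\sin2u+2Sp
\]
shows that the mean of $p(\cdot,s)$ over $J$ is $O(e^{-k}+\gamma)$. Hence $|\bar p|\lesssim e^{-k}+\sqrt k\,\gamma$, and the mean of $p^2$ over the square is $O(e^{-2k}+k\gamma^2)$.

Now sum over a partition into such intervals $J$, with weights $|J|\chi$. On each region used above, $\chi$ varies by $O(B^2e^x)$. By \eqref{crude}, this variation and the term $r^4p^2$ contribute at most $k^2B^Ce^x$. This proves \eqref{PG}.

\emph{Step 3: iteration.} Let $k\ge C\log B$ and $x\le-3k$. Since $\Gamma$ is nondecreasing, \eqref{GP} and \eqref{PG} give
\[
\Gamma(x-k)\le(1-c/k)\,\Gamma(x+1)+Ce^{-2k}.
\]
After $Ck^2$ iterations we obtain $\Gamma(x)\lesssim e^{-k}$ for $x\le-Ck^3$, and then $P(x)\lesssim ke^{-k}$ by \eqref{PG}. Thus $\Gamma(x)+P(x)\lesssim\exp(-c|x|^{1/3})$ for $x\le-C\log^3B$. Summing $P$ over unit intervals completes the proof.
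\end{proof}

\section{Estimates Near One Bubble}
Introduce the Bogomol'nyi variable and the associated energy,
\[
w=u_r-\frac{\sin u}h,\qquad \EE(t,R)=\int_0^R(u_t^2+w^2)\,h\,dr .
\]
The usual energy in $r<R$ equals $\EE(t,R)+2(1-\cos u(t,R))$. This section and the next are devoted to the following result.

\begin{theorem}\label{tower}
Let $a>0$ be sufficiently small, let $\mu_n\to0$, and let $h_n(r)=h(\mu_nr)/\mu_n$. There is no sequence of smooth solutions $u_n$ of \eqref{wm}, with $h_n$ in place of $h$, on $\{|t|\le1,\ r\le7\}$ such that:
\begin{itemize}
\item[(i)] $r^j|D^ju_n|$ is bounded uniformly in $n$, for $j=1,2,3$;
\item[(ii)] $u_n(0,\cdot)\to u_\infty:=\pi\pm Q(a\,\cdot)$ locally uniformly in $r>0$, and $(\partial_tu_n,w_n)(0,\cdot)\to(0,w_\infty)$ in $L^2((0,7),r\,dr)$, where $w_\infty(r)=\pm2aQ'(ar)$;
\item[(iii)] $\iint(\partial_tu_n)^2\,r\,dr\,dt\to0$.
\end{itemize}
\end{theorem}

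Since $u_n(t,0)=0$, condition (ii) says that one bubble is hidden at the origin, inside the bubble $u_\infty$. What matters about $u_\infty$ is that $w_\infty(0)\ne0$. We suppose that such a sequence exists and usually omit the index $n$. All estimates are uniform for large $n$.

\subsection{The first order system}
Equation \eqref{wm} gives
\begin{equation}\label{first}
u_{tt}=w_r+\frac{h'+\cos u}{h}w,\qquad w_t=u_{tr}-\frac{\cos u}hu_t .
\end{equation}
For $X=\sqrt h(u_t+w)$ and $Y=\sqrt h(u_t-w)$ this becomes
\begin{equation}\label{dirac}
\Db X=-\kappa Y,\qquad DY=\kappa X,\qquad \kappa=\frac{h'/2+\cos u}{h}.
\end{equation}
In particular $\Db X^2+DY^2=0$. Hence $\EE(t,R)\le\EE(t',R+|t-t'|)$. Moreover, $\EE$ controls the integrals of $X^2$ along outgoing rays and of $Y^2$ along incoming rays in the domain of dependence. By the choice of $a$, we have $\EE(t,6)\le\delta_0^2$, where $\delta_0$ is a small absolute constant.

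The energy bound and (iii) imply $u_n\to u_\infty$ locally uniformly on $[-1,1]\times(0,6]$. For a fixed cutoff $\chi(r)$, the time derivative of $\int\chi(u_t^2+w^2)h\,dr$ is $-2\int\chi'u_twh\,dr$, which tends to zero in $L^1_t$. Therefore
\begin{equation}\label{unif}
\EE(t,R)\to\int_0^Rw_\infty^2\,r\,dr,\qquad \int_0^Rw\,h\,dr\to\int_0^Rw_\infty\,r\,dr,
\end{equation}
uniformly for $|t|\le1$ and $R\le5$.

For $|t|<1$ define
\[
\eps(t,\rho)=\begin{cases}\EE(t-\rho,4\rho)^{1/2},&\rho<1-|t|,\\ 1,&\text{otherwise},\end{cases}
\qquad N(t,\rho)=\sup_{\rho'\ge\rho}(\rho/\rho')^{3/2}\eps(t,\rho').
\]
If $|t'-t|+\rho'\le\rho$, then $\eps(t',\rho')\le\eps(t,\rho)$. It follows that, in general,
\begin{equation}\label{env}
N(t',\rho')\lesssim\Big(1+\frac{|t'-t|+\rho'}{\rho}\Big)^{3/2}N(t,\rho).
\end{equation}

\begin{lemma}\label{Xlemma}
For $|t|<1$, $r\le4$ and $j=0,1,2$ we have $r^{j+1/2}|D^jX(t,r)|\lesssim N(t,r)$.
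\end{lemma}

\begin{proof}
By (i), the estimate holds with $1$ in place of $N$, and $|D^j\kappa|\lesssim r^{-1-j}$. This settles the region $r\ge(1-|t|)/10$, where $N\gtrsim1$. It also shows that, for $\beta>0$,
\[
M=\sup\frac{r^{5/2}|D^2X(t,r)|}{N(t,r)+\beta}
\]
is finite. Outside that region, interpolate on the outgoing segment from $(t-r/2,r/2)$ to $(t,r)$, on which $\int X^2\lesssim\eps(t,r)^2$. For any $\gamma>0$ this gives
\begin{equation}\label{interp}
r^{1/2}|X|+r^{3/2}|DX|\le(\gamma M+C_\gamma)(N(t,r)+\beta).
\end{equation}
Next, \eqref{dirac} implies $|\Db D^2X|\lesssim r^{-3}(|X|+|Y|)+r^{-2}|DX|$. Integrate backward along the incoming ray until it enters the first region. By \eqref{env}, \eqref{interp} and the flux bound for $Y$, the part of the ray with radius comparable to $r'\ge r$ contributes at most
\[
C(r')^{-5/2}(r'/r)^{3/2}(\gamma M+C_\gamma)(N(t,r)+\beta).
\]
The endpoint value obeys the same bound. Summing over dyadic $r'$ gives $M\le C\gamma M+C'_\gamma$. Take $\gamma$ small and let $\beta\to0$.
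\end{proof}

\subsection{The scale of the bubble}
Let $Q_\lambda=Q(e^s/\lambda)$, so that $\partial_sQ_\lambda=\sin Q_\lambda$ and $\cos Q_\lambda=-\tanh(s-\log\lambda)$. For any $\lambda$, the difference $g=u-Q_\lambda$ solves
\begin{equation}\label{geq}
g_s=(\cos Q_\lambda+O(g))\,g+hw .
\end{equation}
Suppose we integrate away from a point at bounded distance from $\log\lambda$. As long as $g$ is small, the kernel of this equation is then $O(e^{-3|s-s'|/4})$. Starting from a point where $u=\pi/2$, a continuity argument shows that $u(t,\cdot)$ is uniformly $O(\delta_0)$-close on $(0,6)$ to some $Q_\lambda$.

Fix a smooth function $\Phi$ which is $0$ on $(-\infty,\pi/4]$, is $1$ on $[3\pi/4,\infty)$, and has $\Phi'>0$ in between. We define $\lambda(t)$ by
\[
\int_{r<6}\big(\Phi(u)-\Phi(Q_\lambda)\big)ds=0 .
\]
Then still $g=O(\delta_0)$. For an absolute constant $C_0$, the interval $\lambda/C_0\le r\le C_0\lambda$ contains the supports of $\Phi'(u)$ and $\Phi'(Q_\lambda)$, and also a zero of $g$. Moreover,
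\begin{equation}\label{lam}
\lambda'/\lambda=-\int\Phi'(u)u_t\,ds .
\end{equation}
Since $u_n\to u_\infty$, we have $\lambda\to0$ uniformly in $t$. By \eqref{lam} and \eqref{unif}, $|\lambda'|\lesssim\EE(t,C_0\lambda)^{1/2}\to0$ uniformly as well.

For $C_0\lambda\le R\le6$, with all norms taken over $r<R$, we have
\begin{equation}\label{hardy}
\|g\|_{H^1(ds)}\lesssim\|w\|,\qquad \sup r^{-1/2}|g|\lesssim\sup r^{1/2}|w|,\qquad \|g_t\|_{H^1(ds)}\lesssim\|w_t\|+\frac{|\lambda'|}\lambda\|w\| .
\end{equation}
The first two bounds follow by integrating \eqref{geq} from the zero of $g$. The third follows in the same way from
\[
\partial_sg_t-g_t\cos u=hw_t+(\cos u-\cos Q_\lambda)\partial_tQ_\lambda,\qquad \partial_tQ_\lambda=-\frac{\lambda'}\lambda\sin Q_\lambda .
\]
Here the coefficient of the positive homogeneous solution is controlled by the identity $\int\Phi'(u)g_t\,ds=\int(\Phi'(Q_\lambda)-\Phi'(u))\partial_tQ_\lambda\,ds$.

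\subsection{A gain of regularity}
We define the time scale of the solution by
\[
\rho_*(t)=\sup\big\{\rho\le1-|t|:\ |u_t|\le1/\rho\ \text{ on }[t-\rho,t+\rho]\times[0,\rho]\big\}.
\]
This function is positive and $1$-Lipschitz on $(-1,1)$. Below this scale, $N$ controls one more derivative.

\begin{lemma}\label{smoothing}
There is $\vartheta>0$ with the following property. Let $\rho\le\rho_*(t)$ and $N=N(t,\rho)$. Then at time $t$, on $r\le\vartheta\rho$,
\[
\|w_t\|+\|w_r\|\lesssim\frac N\rho,\qquad |w|\lesssim\frac N\rho\Big(\frac\rho r\Big)^{1/4},\qquad |u_t|\lesssim\frac{|\lambda'|}\lambda+\frac N\rho .
\]
If $C_0\lambda\le\vartheta\rho$, then also $|g_t|\lesssim N/\rho$ and $|g|\lesssim N(r/\rho)^{1/2}$.
\end{lemma}

\begin{proof}
Rescale and translate so that $[t-\rho,t]$ becomes $[0,1]$. We work in the region $r\le R:=\vartheta t$, $0<t\le1$, where $|u_t|\le1$. Integrals and norms are over $(0,R)$, and $X$, $Y$ and their derivatives are evaluated at $r=R$. Let $\eps=\sup_t\EE(t,R)^{1/2}$, so that $\eps\le\min(\delta_0,N)$. Set
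\[
V=\frac{2(1+\cos u)}{r^2},\qquad G=\|u_{tt}\|^2+\|w_t\|^2,\qquad H^2=\int(w_t^2+w_r^2+Vw^2)\,r\,dr+\frac{\eps^2}{R^2}.
\]
We have $|\sin u|\le r\sqrt V$, $\|u_t^2\|\le\eps\le RH$, and, by Ladyzhenskaya's inequality, $\|w^2\|\lesssim\eps H$. Consequently
\begin{equation}\label{cubic}
\int|\sin u|\,(r|w_r|+|w|)\,u_t^2\,dr\lesssim RH^2,\qquad \int|\sin u|\,(r|w_r|+|w|)\,w^2\,dr\lesssim\delta_0H^2 .
\end{equation}
An integration by parts gives
\[
\int\Big(w_r+\frac{1+\cos u}rw\Big)^2r\,dr=\int(w_r^2+Vw^2)\,r\,dr+\int w^3\sin u\,dr+(1+\cos u)w^2\big|_{R}+O(\eps^2).
\]
By \eqref{first} and \eqref{cubic}, it follows that $H^2\asymp G+\eps^2/R^2$.

\emph{Step 1: energy.} Differentiating \eqref{dirac} in time, we find
\[
G'=\tfrac{1+\vartheta}2X_t^2-\tfrac{1-\vartheta}2Y_t^2+2\int u_t\sin u\,(u_tw_t-wu_{tt})\,dr .
\]
Let $\tilde G=G-2\int u_t^2w\sin u\,dr$, which is $G+O(RH^2)$. In the derivative of $\tilde G$, the integral above is replaced by
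\[
-\int\big(2u_t^3\cos u+6u_tu_{tt}\sin u\big)w\,dr+O\Big(\frac{X^2+Y^2}R\Big).
\]
The term containing $u_{tt}$ is $O(H^2)$. We claim the same for the term containing $u_t^3$. If $R\le C_0\lambda$, this holds because $V\gtrsim r^{-2}$. Otherwise $|\lambda'|/\lambda\lesssim1$ by \eqref{lam}, so $|u_t|\lesssim|\sin u|+|g|+|g_t|$. We then use \eqref{cubic} and the bound $\|g/r\|+\|g_t/r\|\lesssim H$ from \eqref{hardy}. Thus
\begin{equation}\label{en2}
\tilde G'\le-\tfrac14Y_t^2+C\Big(H^2+X_t^2+\frac{X^2+Y^2}R\Big).
\end{equation}

\emph{Step 2: virial.} From \eqref{first},
\[
w_{tt}-w_{rr}-\frac{w_r}r+Vw=\frac{\sin u}h(u_t^2-w^2)+O(|w|+r|w_r|).
\]
Let $\mathcal V=\int w_t(rw_r+\frac12w)\,r\,dr$, which is $O(RH^2)$. The left side of the equation contributes to $\mathcal V'$ the interior terms
\[
-\frac12\int(w_t^2+w_r^2)\,r\,dr+\frac12\int(V+rV_r)w^2\,r\,dr .
\]
Here $V+rV_r=-V-2r^{-1}u_r\sin u\le-V-2r^{-1}w\sin u$. Using \eqref{cubic} and collecting the boundary terms, we obtain, for small $\vartheta$ and $\delta_0$,
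\begin{equation}\label{vir}
\mathcal V'\le-\tfrac13H^2+C\Big(\frac{\eps^2}{R^2}+RX_t^2+RY_t^2+\frac{X^2+Y^2}R\Big).
\end{equation}

\emph{Step 3: conclusion.} The constants so far do not depend on $\vartheta$. Let $F=MR\,\tilde G+\mathcal V$. We choose $M$ large and then $\vartheta$ small, after which constants may depend on both. For large $M$, the term $RY_t^2$ in \eqref{vir} is absorbed by \eqref{en2}, and $F\ge RH^2-C\eps^2/R$. For $M\vartheta$ small, $F\le tH^2/8$, and the terms of size $M\vartheta H^2$ in $F'$ are absorbed by \eqref{vir}. Lemma \ref{Xlemma} and the identity $2X_t=DX-\kappa Y$ give $X^2\lesssim N^2/t$ and $X_t^2\lesssim N^2/t^3+Y^2/t^2$. Therefore
\[
F'\le-\tfrac14H^2+C\Big(\frac{N^2}{t^2}+\frac{Y^2}t\Big),\qquad\text{and hence}\qquad (t^2F)'\le C(N^2+tY^2).
\]
We also have $\frac d{dt}\EE(t,R)=\frac{1+\vartheta}2X^2-\frac{1-\vartheta}2Y^2$. Multiplying by $t$ and integrating shows that $\int_0^1tY^2dt\lesssim N^2$. Since $u$ is smooth, $t^2F\to0$ as $t\to0$. We conclude that $H(1)\lesssim N$.

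The bound on $|w|$ is the radial Sobolev inequality. If $C_0\lambda\le R$, the remaining bounds follow from \eqref{hardy}. If not, integrate $\partial_su_t-u_t\cos u=hw_t$ from a point $r\asymp R$ at which $|u_t|\lesssim N$. This gives $|u_t|\lesssim N$.
\end{proof}

\section{The Exclusion of a Second Bubble}
A \emph{frame} is a sequence $(t_n,\rho_n)$ with $t_n$ in a compact subset of $(-1,1)$ and $\rho_n\to0$. To work in a frame means to replace $u_n$ by $u_n(t_n+\rho_nt,\rho_nr)$, and to rescale $h$, $\lambda$, $\rho_*$ and the arguments of $\eps$ and $N$ accordingly. We write $\nu=N(t_n,\rho_n)$. By \eqref{unif}, $\nu\to0$. A compact interval of rescaled time is \emph{slow} if the rescaled $\rho_*$ is bounded below on it, uniformly for large $n$. Expressions which contain $t_n$ refer to the original variables. We pass to subsequences freely.

We shall use the following selection procedure from \cite{PQS}. Given $t$ and $b\ge1$ with $3b\rho_*(t)<1-|t|$, there is $t'$ such that
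\begin{equation}\label{doubling}
|t'-t|\le2b\rho_*(t),\qquad\rho_*(t')\le\rho_*(t),\qquad \rho_*\ge\tfrac12\rho_*(t')\ \text{ within distance $b\rho_*(t')$ of $t'$}.
\end{equation}
To find it, start at $t$ and keep moving to a point at which the last condition fails. Each move at least halves $\rho_*$, so the process stops.

\begin{lemma}\label{speed}
(a) Suppose that in some frame all compact intervals are slow and $\lambda'/\lambda\to0$ locally uniformly. Then $\rho_*(t_n)/\rho_n\to\infty$.

(b) In the original variables, $\lambda/\rho_*\to0$ locally uniformly on $(-1,1)$.
\end{lemma}

\begin{proof}
(a) Fix a compact time interval. Lemma \ref{smoothing} gives $c>0$ such that $u_t\to0$ uniformly for $r\le c$, and $Y\to0$ uniformly on $r=c$. By Lemma \ref{Xlemma}, $X\to0$ locally uniformly in $r>0$. Integrating $DY=\kappa X$ outward from $r=c$, we find that $u_t\to0$ uniformly on bounded sets. This proves the claim.

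(b) Suppose that $\rho_*(t_n)\lesssim\lambda(t_n)$. Apply \eqref{doubling} with $b_n\to\infty$ so slowly that $b_n\sup(\lambda+|\lambda'|)\to0$. In the frame $(t_n',\rho_*(t_n'))$ all compact intervals are slow, $\lambda\gtrsim1$, and $\lambda'\to0$. This contradicts (a).
\end{proof}

By (b) and \eqref{lam}, we have $|\lambda'|/\lambda\lesssim1/\rho_*(t)$ on $[t-\rho_*(t),t+\rho_*(t)]$, for $t$ in a compact subset of $(-1,1)$.

\begin{proposition}\label{limit}
Consider a frame with $L:=\log(\rho_n/\lambda(t_n))\to\infty$. Along a subsequence there are constants $W\in\RR$ and $K\ge0$ with the following properties.
\begin{itemize}
\item[(a)] For every $t$, $(u_t,w)/\nu\rightharpoonup(0,W)$ in $L^2(r\,dr)$ on bounded sets. For every $t$ and $R>0$, $\EE(t,R)/\nu^2\to K+W^2R^2/2$.
\item[(b)] Uniformly for $t,t'$ in a slow interval,
\begin{equation}\label{force}
\frac{2L}\nu\big(\lambda'(t)-\lambda'(t')\big)\to-W(t-t').
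\end{equation}
\item[(c)] If $K>0$, then $\rho_*(t_n)/\rho_n\to\infty$.
\end{itemize}
\end{proposition}

Thus $-W$ is the force on the bubble, and $K$ is its kinetic energy.

\begin{proof}
\emph{Step 1: the weak limit.} By \eqref{env} and Lemma \ref{Xlemma},
\begin{equation}\label{growth}
\EE(t,r)^{1/2}+\sum_{j=0}^2r^{j+1/2}|D^jX|\lesssim\nu\,(1+|t|+r)^{3/2}.
\end{equation}
In the frame, $\lambda\to0$ and $g\to0$ locally uniformly, so $\kappa\to-1/(2r)$ locally uniformly in $r>0$. By \eqref{dirac}, a subsequence of $(X,Y)/\nu$ converges weakly on each time slice, locally uniformly in $t$. The limit satisfies the hypotheses of Lemma \ref{liouville} in the appendix. This gives the first assertion in (a).

The function $X/\nu$ is locally Lipschitz along outgoing rays. By the flux bound for $Y$, it is locally H\"older along incoming rays. So it converges locally uniformly in $r>0$. Now $\frac d{dt}\EE(t,t-\eta)=X^2(t,t-\eta)$ for $t>\eta$. Hence, by Helly's theorem, we may assume that
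\[
\EE(t,R)/\nu^2\to K(t-R)+W^2R^2/2\qquad\text{for all $t$ and all $R>0$},
\]
for a function $K$ of one variable. By weak lower semicontinuity on discs and annuli, $K$ is nonnegative and nonincreasing. We shall show that it is constant.

\emph{Step 2: slow intervals.} On a slow interval, Lemma \ref{smoothing} applies on some fixed disc $r\le c$. Hence $(u_t,w)/\nu$ is bounded in $H^1_{\rm loc}(0,c)$ and converges strongly in $L^2_{\rm loc}(0,c)$. So $K$ is constant on $(t-c,t)$. Since a slow interval can be slightly enlarged, $K$ is constant near each of its points.

On a small disc $r<\gamma$ we have $\|g_t\|+\|w\|\lesssim\gamma^{3/4}\nu$ and $\|\partial_tQ_\lambda\|^2=4\lambda'^2(L+O_\gamma(1))$. Letting $\gamma\to0$ after $n\to\infty$, we get
\begin{equation}\label{mass}
|\lambda'|\lesssim\nu L^{-1/2},\qquad 4L\lambda'(t)^2/\nu^2\to K(t).
\end{equation}

To prove (b), let $\chi(r)$ be a cutoff which equals $1$ near $0$ and is supported in $r<c$. Put $f=\chi\sin Q_\lambda/(2\lambda)$. Then $|hf|\lesssim1$, and $hf\to\chi$ locally uniformly in $r>0$. By \eqref{first},
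\[
\frac d{dt}\int fu_th\,dr=\int f_tu_th\,dr+\int(\cos u-\cos Q_\lambda)fw\,dr-\int\chi'\,\frac{h\sin Q_\lambda}{2\lambda}\,w\,dr .
\]
Since $|u_t|\lesssim1$, the first term is $O(|\lambda'|)=o(\nu)$. By Lemma \ref{smoothing}, the second is $O(\nu^2\int_0^cr^{-3/4}dr)=o(\nu)$. The third, with its sign, is $\nu W+o(\nu)$. On the other hand, $g_t/\nu$ is bounded and tends weakly to zero, uniformly in $t$. Therefore
\[
\int fu_th\,dr=\int f\,\partial_tQ_\lambda\,h\,dr+o(\nu)=-2L\lambda'+o(\nu).
\]
Integration in time gives \eqref{force}.

\emph{Step 3: the conclusion under an extra hypothesis.} Assume that for each compact interval $I$ and all large $n$,
\begin{equation}\label{morrey}
\eps(t,\rho)\le C_I\,\nu\rho^{1/2}\qquad\text{whenever }t\in I,\ \rho_*(t)\le\rho\le1 .
\end{equation}
For fixed $\rho$, the limit of $\eps(t,\rho)^2/\nu^2$ is at least $K(t-5\rho)\ge K(t-)$. So if $K(t-)>0$, then $\liminf\rho_*(t)>0$. Such a $t$ has a slow neighborhood, and $K$ is constant near $t$ by Step 2. A nonnegative nonincreasing function with this property is constant. This proves (a).

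If $K>0$, all compact intervals are slow. By \eqref{mass}, $|\lambda'(0)|\asymp\nu L^{-1/2}$, while by \eqref{force}, $\lambda'$ varies by $O(\nu/L)$ on compact intervals. Hence $\lambda'(t)=(1+o(1))\lambda'(0)$ locally uniformly. As $\lambda$ stays positive, this forces $\lambda'/\lambda\to0$ locally uniformly. Lemma \ref{speed}(a) now gives (c).

\emph{Step 4: proof of \eqref{morrey}.} Fix $b>1$ and let $d(t)=b-|t|$. It suffices to bound
\[
Z=\sup\Big\{\Big(\frac{d(t)}\rho\Big)^{1/2}\frac{\eps(t,\rho)}\nu:\ |t|<b,\ \rho_*(t)\le\rho\le d(t)\Big\},
\]
which is finite for each $n$. Suppose that $Z\to\infty$. Choose $(t',\rho')$ attaining at least $Z/2$, and write $d'=d(t')$ and $\eps'=\eps(t',\rho')$. Since $\eps'\lesssim\nu$, we have $\rho'/d'\to0$. By the choice of $(t',\rho')$,
\begin{equation}\label{sel}
\eps(t,\rho)\le4(\rho/\rho')^{1/2}\eps'\qquad\text{if }|t-t'|\le d'/2,\ \rho_*(t)\le\rho\le d'/2 .
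\end{equation}
For $\rho\ge d'/2$, \eqref{env} gives $(\rho'/\rho)^{3/2}\eps(t',\rho)\lesssim(\rho'/d')^{3/2}\nu=o(\eps')$. Thus $N(t',\rho')\asymp\eps'$.

Now regard $(t',\rho')$ as a new frame. It has $L\to\infty$ by Lemma \ref{speed}(b), and it satisfies \eqref{morrey} by \eqref{sel}. So Steps 1--3 apply to it, with constants $W'$ and $K'$. Since $N(t',\rho')\asymp\eps'$, we have $K'+8W'^2>0$. By \eqref{sel}, $K'+8W'^2x^2\lesssim x$ for all $x\ge1$. Hence $W'=0$ and $K'>0$. Then (c) contradicts $\rho_*(t')\le\rho'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
Let $\iota$ be the sign of $w_\infty(0)$. For $|t|\le\frac12$ and small $\rho$, put
\[
\alpha(t,\rho)=\frac{\iota}{\sqrt8\,\rho\,N(t,\rho)}\int_0^{4\rho}w(t-\rho,r)\,h\,dr .
\]
This is continuous in $\rho$. In the situation of Proposition \ref{limit}, $\alpha(t_n,\rho_n)\to\sqrt8\,\iota W$. By \eqref{unif}, we can choose $\bar\rho_n\to0$ so slowly that $\lambda\le\bar\rho_n^{\,3}$ and
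\[
N(t,\rho)=(1+o(1))\sqrt8\,|w_\infty(0)|\,\rho,\qquad \alpha(t,\rho)\to1,
\]
uniformly for $|t|\le\frac12$ and $\bar\rho_n\le\rho\le2\bar\rho_n$.

\emph{Step 1: $\rho_*/\bar\rho_n\to0$ uniformly on $[-\frac12,\frac12]$.} Otherwise some frame $(t_n,\bar\rho_n)$ has a slow neighborhood of $0$. In this frame $W\ne0$ and $\nu\asymp\bar\rho_n$. By \eqref{force}, $\nu\lesssim L\sup|\lambda'|\lesssim Le^{-L}$, where the supremum is over that neighborhood. This is impossible, because $e^{-L}\le\bar\rho_n^{\,2}$.

\emph{Step 2: the force keeps its sign down to the scale $\rho_*$.} We claim that, for large $n$,
\[
\alpha(t,\rho)>\tfrac12\qquad\text{whenever }|t|\le\tfrac12,\ \rho_*(t)\le\rho\le2\bar\rho_n .
\]
If this fails at $t_n$, let $\rho_n<\bar\rho_n$ be the largest scale at which it fails. Then $\alpha(t_n,\rho_n)=\frac12$ and $\alpha(t_n,2\rho_n)>\frac12$. Proposition \ref{limit} applies to $(t_n,\rho_n)$ by Lemma \ref{speed}(b). It gives $K=0$ and $\sqrt8\,\iota W=\frac12$. Hence $\eps(t_n,x\rho_n)/\nu\to x/2$, uniformly for $x\in[1,2]$ by monotonicity. But
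\[
\nu=\max\Big(\sup_{1\le x\le2}x^{-3/2}\eps(t_n,x\rho_n),\ 2^{-3/2}N(t_n,2\rho_n)\Big).
\]
So $N(t_n,2\rho_n)=2^{3/2}\nu$ for large $n$. Then $\alpha(t_n,2\rho_n)\to2^{-3/2}<\frac12$, a contradiction.

In particular, $\iota W>0$ in every frame $(t_n,\rho_*(t_n))$ with $|t_n|\le\frac12$.

\emph{Step 3: two near collapses.} Apply \eqref{doubling} at $t=\pm\frac14$, with $b_n\to\infty$ and $b_n\bar\rho_n\to0$. We obtain times $t_n^\pm\to\pm\frac14$ such that all compact intervals are slow in the frames $(t_n^\pm,\rho_*(t_n^\pm))$. In either frame let $\Lambda_n(t)=\lambda(t)/\lambda(0)$. On any compact interval we have $|\Lambda_n'|\le C\Lambda_n$ for large $n$, and \eqref{force} reads
\[
\Lambda_n'(t)-\Lambda_n'(0)=-c_n(Wt+o(1)),\qquad c_n>0 .
\]
Since $W\ne0$, the numbers $c_n$ are bounded. So a subsequence of $\Lambda_n$ converges in $C^1_{\rm loc}(\RR)$ to a polynomial $\Lambda$ of degree at most two. It is positive on $\RR$, because $|\Lambda'|\le C\Lambda$ and $\Lambda(0)=1$. It is not constant, by Lemma \ref{speed}(a). Hence $\Lambda''>0$. This shows that $\iota=-1$, and that $\Lambda(t)\to\infty$ as $|t|\to\infty$.

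\emph{Step 4: the maximum between them.} Let $\hat t_n$ maximize $\lambda$ on $[t_n^-,t_n^+]$. By Step 3, $\lambda(\hat t_n)/\lambda(t_n^\pm)\to\infty$. Within distance $\rho_*(\hat t_n)$ of $\hat t_n$, the function $\lambda$ changes by a bounded factor. So this neighborhood lies inside $(t_n^-,t_n^+)$. In the frame $(\hat t_n,\rho_*(\hat t_n))$, the interval $[0,\frac12]$ is slow, $\lambda'(0)=0$, and $W<0$. Integrating \eqref{force} gives
\[
\frac{2L}\nu\big(\lambda(\tfrac12)-\lambda(0)\big)\to-\frac W8>0 .
\]
This contradicts the choice of $\hat t_n$.
\end{proof}

\section{The Blow Up Criterion: Proof of Theorems \ref{main} and \ref{criterion}}
We return to the setting of Sections 2 and 3.

\begin{proposition}\label{quiet}
There is $\delta=\delta(h,T)>0$ with the following property. Suppose that $\rho\le\delta$, $3\rho\le t_*\le T-4\rho$, and
\begin{equation}\label{max}
\frac1\tau\int_{|t-t_*|\le\tau}\int_{r<\rho}(p^2+z^2)\,ds\,dt\le\delta\qquad\text{for all }0<\tau\le3\rho .
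\end{equation}
Then $|u(t_*,r)|<3\pi/2$ for $r\le\delta\rho B^{-16}$.
\end{proposition}

\begin{proof}
Suppose that there is a sequence of counterexamples with $\delta\to0$. The numbers $B$, $\rho$ and $t_*$ may vary along it. We shall verify the hypotheses of Theorem \ref{tower}.

\emph{Step 1: the slice $t=t_*$.} Letting $\tau\to0$ in \eqref{max} shows that $p,z\to0$ in $L^2(\{r<\rho\},ds)$ on this slice. Put $y=hDu$ and $\xi=y-\sin u=p+hw$. Equation \eqref{wm} gives the exact identities
\begin{equation}\label{pend}
u_s=y-p,\qquad y_s=\tfrac12\sin2u+z,\qquad \xi_s+\xi\cos u=z+p\cos u .
\end{equation}
Let $s_1$ be the first point at which $|u|=\pi/4$. Replacing $u$ by $-u$ if necessary, assume that $u(s_1)=\pi/4$. On $(-\infty,s_1]$ we have $\cos u\ge1/\sqrt2$, and $\xi$ vanishes at $-\infty$. By the last equation in \eqref{pend}, $\xi\to0$ in $H^1(-\infty,s_1+b)$ for each fixed $b$. Since $u_s=\sin u+\xi-p$, the function $u(s_1+\cdot)$ converges locally uniformly to a translate of $Q(e^s)$. Fix $b$ such that this limit is within $\pi/8$ of $\pi$ on $[b,\infty)$.

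As $|u|$ reaches $3\pi/2$, there is a first point $s_2>s_1+b$ at which $|u-\pi|=\pi/4$. We have $s_2-s_1\to\infty$, and the corresponding radius satisfies $r_2\le\delta\rho B^{-16}$. Since $u$ is bounded on $[s_2-1,s_2]$, the first two equations in \eqref{pend} show that $y(s_2)$ is bounded. They then give
\begin{equation}\label{quad}
|u(t_*,r)|\lesssim1+\log^2(r/r_2)\qquad\text{for }r\le\rho .
\end{equation}

A subsequence of $(u-\pi,y)(s_2+\cdot)$ converges locally uniformly to $(v,v_s)$, where $v_{ss}=\frac12\sin2v$, $|v(0)|=\pi/4$, and $|v|\le\pi/4$ for $s\le0$. The function $v^2$ is convex and bounded for $s\le0$, and it follows that $v$ and $v_s$ tend to zero at $-\infty$. Hence $v$ is a translate of $\pm Q(e^s)$.

On $[s_1+b,s_2]$ we have $\cos u\le-1/\sqrt2$. Integrating the equation for $\xi$ backward from $s_2$, we obtain for fixed $x>0$
\[
\|\xi\|_{L^2(-\infty,s_2-x)}\lesssim e^{-x/2}+o(1).
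\]
Define $\mu$ by $Q(ar_2/\mu)=\pi/4$, and consider the rescaled solutions $u(t_*+\mu t,\mu r)$. We have just shown that they satisfy (ii) of Theorem \ref{tower}. Condition (iii) follows from \eqref{max} with $\tau=\mu$.

\emph{Step 2: condition (i).} By Lemma \ref{incoming}, it suffices to bound $m(t,r)$ for $|t-t_*|\le\mu$ and $r\le7\mu$. The term $Br^{1/8}$ is bounded. Let $(t',r')$ be a point on the backward incoming ray from $(t,r)$. There are three cases.

If $r'\le\mu$, then $\EE(t',r')\le\EE(t_*,3\mu)\lesssim1$, so $|u(t',r')|\lesssim1$ by \eqref{sup}.

If $\mu\le r'\le\rho$, then $|t'-t_*|\le2r'$. Integrate $Dp=z/h$ along outgoing rays starting at radii in $[r'/2,r']$, and use \eqref{max} with $\tau=3r'$. This gives
\[
|u(t',r')-u(t_*,r')|^2\lesssim\frac1{r'}\int_{|t-t_*|\le2r'}p(t,r')^2dt\lesssim\delta .
\]
By \eqref{quad}, $|u(t',r')|\lesssim1+\log^2(r'/\mu)$, so $(r/r')^{1/8}|u|$ is bounded.

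If $r'\ge\rho$, then $(r/r')^{1/8}|u|\lesssim(\mu/\rho)^{1/8}B^2\lesssim1$.

Thus (i) holds as well, and this contradicts Theorem \ref{tower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
We may assume that $B$ is large. Choose $T''<T'<T$ with $\operatorname{supp}\varphi\subset(0,T'')$. Let $\rho=\exp(-C_1\log^3B)$, with $C_1$ so large that the integral in Proposition \ref{decay} is at most $\delta B^{-2}$. By the Hardy--Littlewood maximal inequality, the hypotheses of Proposition \ref{quiet} hold for all $t_*\in[0,T'']$ outside a set of measure $O(B^{-2})$. On the exceptional set we use $|u|\lesssim B^2$. With $r_1=\delta\rho B^{-16}$, we obtain
\begin{equation}\label{avg}
\int_0^{T''}|u(t,r)|\,dt\lesssim1\qquad\text{for all }r\le r_1 .
\end{equation}

Let $\zeta$ be the function of Lemma \ref{adjoint}. Let $\chi(r)$ be a cutoff at scale $r_1$ which vanishes for $r\le r_1/2$ and equals $1$ for $r\ge r_1$. Write $\Delta=\partial_r^2+(h'/h)\partial_r$. Testing \eqref{wm} against $\chi\zeta$ gives
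\[
\int\chi\,(u_1\zeta-u_0\zeta_t)\big|_{t=0}\,h\,dr=\iint\chi\zeta\,\frac{\sin2u}{2h}\,dr\,dt-\iint u\,(\zeta\Delta\chi+2\chi'\zeta_r)\,h\,dr\,dt .
\]
By \eqref{green}, the left side is $\int\varphi\,\psi(t,0)\,dt+O(1)$. Since $|\zeta|\lesssim1+|\log r|$, the first term on the right is $O(\log^2r_1)$. The second is $O(|\log r_1|)$ by \eqref{avg}. As $|\log r_1|\lesssim\log^3B$, this proves \eqref{crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By time reversal it is enough to consider $t>0$. Let $\psi$ solve \eqref{free} with data $(u_0,u_1)$. Suppose that $\psi(\cdot,0)$ does not vanish identically on $(0,T)$, for some $T<\ell$. Choose $\varphi\in C_c^\infty(0,T)$ with $\int\varphi\,\psi(t,0)\,dt\ne0$. For the data $A(u_0,u_1)$, the left side of \eqref{crit} is a positive multiple of $A$, and the right side is $O(\log^6A)$. So for all large $A$ the lifespan is at most $T$. On a closed surface the same argument applies at the second pole, with $\psi(\cdot,\ell)-u_0(\ell)$ in place of $\psi(\cdot,0)$. It remains to show that such a $T$ exists.

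Let $\Sigma$ be closed, and suppose that $\psi(\cdot,0)=0$ and $\psi(\cdot,\ell)=u_0(\ell)$ on $(0,\ell)$. Apply Lemma \ref{unique} at both poles. At time $\ell/2$ we find that $(\psi,\psi_t)=(0,0)$ for $r<\ell/2$, and $(\psi,\psi_t)=(u_0(\ell),0)$ for $r>\ell/2$. Finite energy forces $u_0(\ell)=0$. Thus $\psi\equiv0$, contrary to our assumption.

Let $\Sigma=\RR^2$, and suppose that $\psi(t,0)=0$ for large $t$. Expand \eqref{poisson} in powers of $1/t$. The term containing $u_0$ produces the even powers, and the term containing $u_1$ the odd ones. Hence $\int u_0r^{2j+1}dr=\int u_1r^{2j+1}dr=0$ for all $j\ge0$. Since the data have compact support, they vanish, again a contradiction.
\end{proof}

Finally, we prove remark (3). Let $d$ be the distance from the support of the data to the poles. Until time $d$ the solution vanishes near the poles. Away from them \eqref{wm} is a one dimensional wave equation with a globally Lipschitz nonlinearity. So the lifespan is at least $d$. On the other hand, $\psi$ is even or odd in $t$, and it vanishes near the poles for small $|t|$. If its trace at the nearest pole vanished on $(0,T)$ for some $T>d$, it would vanish on $(-T,T)$. Lemma \ref{unique} would then contradict the definition of $d$. So the proof above applies with every $T\in(d,\ell)$.

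\section{Appendix}
Here we prove the facts about the free equation which were used above.

\begin{lemma}\label{unique}
Let $\psi$ be a solution of \eqref{free} of locally finite energy, with $\psi(\cdot,0)=0$ on $(t_1,t_2)$. Then $\psi=0$ for $t_1+r<t<t_2-r$, $r<\ell$.
\end{lemma}

\begin{proof}
After mollification in time, $\psi$ is a smooth radial function. Since $\Delta^j\psi=\partial_t^{2j}\psi$ vanishes at the pole for all $j$, the function $\psi$ vanishes there to infinite order. The quantity $e(r)=\int_{t_1+r}^{t_2-r}(\psi_t^2+\psi_r^2)\,dt$ satisfies $e'\le Ce/r$ for $r$ in compact subsets of $[0,\ell)$. Hence $r^{-C}e$ is nonincreasing and tends to zero as $r\to0$, so $e=0$.
\end{proof}

\begin{lemma}\label{adjoint}
Let $\varphi\in C_c^\infty(0,T'')$, where $T''<\ell$. There is a solution $\zeta$ of \eqref{free} in $\{t\ge0,\ r>0\}$, supported in $t+r<T''$, such that $|\zeta|+|\zeta_t|\lesssim1+|\log r|$, $|\zeta_r|\lesssim1/r$, and
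\begin{equation}\label{green}
\int\varphi(t)\psi(t,0)\,dt=\int(u_1\zeta-u_0\zeta_t)\big|_{t=0}\,h\,dr
\end{equation}
for every finite energy solution $\psi$ of \eqref{free} with data $(u_0,u_1)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the advanced solution of the wave equation on $\Sigma$ with the point source $2\pi\varphi(t)$ at the pole. Its support is as stated, by finite speed of propagation. Write $\zeta=-\varphi(t)\chi(r)s(r)+\tilde\zeta$, where $\chi$ is a cutoff equal to $1$ near $r=0$. Then $\tilde\zeta$ solves the wave equation with a source which, together with its time derivatives, is $O(1+|\log r|)$. By energy and elliptic estimates, all time derivatives of $\tilde\zeta$ lie in $H^2$, and so are bounded. Hence $\Delta\tilde\zeta=O(1+|\log r|)$, and $\tilde\zeta_r$ is bounded. Since $-h\zeta_r\to\varphi$ as $r\to0$, Green's formula gives \eqref{green} for smooth $\psi$. The general case follows by mollification in time.
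\end{proof}

\begin{lemma}\label{liouville}
Let $X=\sqrt r(v+w)$ and $Y=\sqrt r(v-w)$ solve \eqref{dirac} on $\RR\times(0,\infty)$, with $\kappa=-1/(2r)$. Suppose that $\int_0^R(X^2+Y^2)\,dr$ is locally bounded in $t$ for each $R$, and that
\[
r^{j+1/2}|D^jX|\lesssim(1+|t|+r)^{3/2},\qquad j=0,1,2 .
\]
Then $v=0$ and $w$ is constant.
\end{lemma}

\begin{proof}
In terms of the vector field $\mathbf v=v\,x/|x|$, the system reads $\mathbf v_t=\nabla w$, $w_t=\operatorname{div}\mathbf v$ on $\RR^2\setminus\{0\}$. The solution is locally square integrable, and a point has zero capacity. So the system holds across the origin. After mollification in time we may assume that the solution is smooth.

Let $f(t)=w(t,0)$. By Lemma \ref{unique}, $w=\frac1\pi\int_0^\pi f(t+r\cos\theta)\,d\theta$. The equation $\operatorname{div}\mathbf v=w_t$ then gives $v=\frac1\pi\int_0^\pi f(t+r\cos\theta)\cos\theta\,d\theta$. In the coordinates $\eta=t-r$ and $\beta=t+r$, these formulas yield
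\[
\sqrt r\,X=\frac1\pi\int_\eta^\beta f(\sigma)\sqrt{\frac{\sigma-\eta}{\beta-\sigma}}\,d\sigma .
\]
By Abel's inversion formula,
\[
f(\sigma)=\frac{I'(\sigma)}{\sqrt{\sigma-\eta}},\qquad I(\sigma)=\int_\eta^\sigma\frac{(\sqrt rX)(\eta,\beta)}{\sqrt{\sigma-\beta}}\,d\beta .
\]
Fix $\sigma$ and take $\eta=-R$, with $R$ large. Split $I$ by a smooth cutoff at $\beta\approx-R/2$. In the part away from $\beta=\sigma$, differentiate the kernel. In the other part, where $r\asymp R$, move the derivatives onto $\sqrt rX$ and the cutoff. Since $2\partial_\beta=D$, this gives $I^{(j)}(\sigma)=O(R^{2-j})$ for $j=1,2$. Hence $f'(\sigma)=O(R^{-1/2})$. Letting $R\to\infty$, we see that $f$ is constant.
\end{proof}

\end{document}
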